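# Finite-time blow-up for the viscous non-resistive MHD equations in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible MHD equations with full viscosity and no resistivity form singularities in finite time on $\mathbb R^2$ and $\mathbb R^3$, with no external force. The fluid starts at rest. The initial magnetic field is compactly supported, Hölder continuous, smooth outside one point and arbitrarily small, and it lies in a class where strong solutions exist locally and are unique. In three dimensions the solution is axisymmetric, with swirl-free velocity and azimuthal magnetic field. We find the exact integrability threshold in that class: solutions are global if $b_\theta/r\in L^{3,\infty}$, and they can blow up if $b_\theta/r$ is only in $L^k$, for any given $k<3$.

## 1. Introduction

On $\mathbb R^d$, $d\in\{2,3\}$, consider
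$$
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=b\cdot\nabla b,\qquad
\partial_tb+u\cdot\nabla b=b\cdot\nabla u,\qquad
\operatorname{div}u=\operatorname{div}b=0. \tag{1}
$$
Whether viscosity alone prevents singularities in (1) is a long-standing question, even for $d=2$. With magnetic diffusion added, the planar problem is globally regular [ST].

### Previous results

Local existence and uniqueness are known for $b_0\in H^s$ with $s>d/2$ [FMRR], in critical Besov spaces [CMRR, LTY], and for Hölder continuous $b$ and $\nabla u$ [Co]. Global solutions exist near a uniform field [LXZ].

For large data, Lei [Le] proved global regularity in the class
$$
u=u_r(t,r,z)e_r+u_z(t,r,z)e_z,\qquad b=b_\theta(t,r,z)e_\theta, \tag{2}
$$
for $H^2$ data with $b_\theta/r\in L^\infty$. Jiu, Yu and Zheng [JYZ] showed that vertical viscosity suffices for $H^s$ data, $s>5/2$. Ai and Li [AL] removed Lei's assumption on $b_\theta/r$ when $b_0\in H^2$. All three proofs rest on the transport of $b_\theta/r$.

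The negative results known to us for (1) concern norm inflation in endpoint or supercritical spaces [CNY, N1, N2]. Blow-up is known for a one-dimensional MHD model [DY], and has been announced for the three-dimensional Navier–Stokes equations with a force [OA]. We know of no earlier finite-time singularity for the unforced system (1) in a class with local existence and uniqueness.

### Results

Write $f=b\cdot\nabla b:=\operatorname{div}(b\otimes b)$. Given $p\in(d,\infty)$, fix $\bar p<\infty$ with $2/\bar p<1-d/p$, and put
$$
\mathcal L=L^2\cap L^p,\qquad \mathcal W=H^2\cap W^{2,p},\qquad
\mathcal X_T=L^{\bar p}(0,T;\mathcal W)\cap W^{1,\bar p}(0,T;\mathcal L).
$$
By the trace theorem, $\mathcal X_T\subset C([0,T];H^1\cap C^{1,\alpha})$ for some $\alpha>0$.

Divergence-free data are *admissible* if $e^{t\Delta}u_0\in\mathcal X_1$ (for example, $u_0\in\mathcal W$), $b_0$ is bounded and compactly supported, and $f_0=b_0\cdot\nabla b_0\in L^p$. A *strong solution* on $[0,T]$ is a distributional solution with $u\in\mathcal X_T$ and $b$ bounded. Proposition 3 below shows that admissible data have a unique maximal strong solution.

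**Theorem 1 (blow-up).** Let $d\in\{2,3\}$, $0\le s_0<d/2$, $d<q<\infty$ and $4\le Q<\infty$. There exist $p>d$, $s>d/q$ and a compactly supported divergence-free field
$$
b_*\in C^\infty(\mathbb R^d\setminus\{0\})\cap H^{s_0}\cap W^{s,q},\qquad b_*\cdot\nabla b_*\in L^p,
$$
such that, for every sufficiently small $\delta>0$, the strong solution with data $(0,\delta b_*)$ has the following properties.

1. Its maximal time $T$ is finite, and $T\asymp\delta^{-2}$. For some $\alpha>0$, $\nabla u$ and $b$ are bounded in $C^\alpha$ on compact subintervals of $[0,T)$.
2. As $t\uparrow T$,
$$\|b(t)\|_\infty\asymp(T-t)^{-1/2},\qquad \|\nabla u(t)\|_\infty\asymp(T-t)^{-1}.$$
3. $\sup_{t<T}\big(\|u\|_\infty+\|\nabla u\|_Q+\|b\|_Q\big)<\infty$.
4. If $d=3$, the solution has the form (2).

The Navier–Stokes equations are globally regular both in the plane and for axisymmetric flows without swirl. The singularity is therefore caused by the magnetic field.

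**Theorem 2 (global existence at the threshold).** Let $d=3$, and let $(u_0,b_0)$ be admissible data of the form (2) with $u_0\in\mathcal W$. If $b_{0,\theta}/r\in L^{3,\infty}(\mathbb R^3)$, then the strong solution is global.

Azimuthal fields satisfy $|b_\theta/r|\le|\nabla b|$. By Sobolev embedding, the two theorems give two sharp statements within the class (2).

- The condition $b_{0,\theta}/r\in L^k$ guarantees global existence if and only if $k\ge3$.
- If $q\le3$, every compactly supported $b_0\in W^{s,q}$ with $s>3/q$ gives a global solution. For each $q>3$, this fails for some $s>3/q$.

Theorem 2 also covers every compactly supported azimuthal $b_0\in C^{1/3}$, since then $|b_{0,\theta}/r|\le Cr^{-2/3}$ and $|f_0|\le Cr^{-1/3}$.

The field $b_*$ is not smooth at the origin, and its Hölder exponent is small. We do not settle the problem for smooth data, or for $b_0\in H^s$ with $s>d/2$. Since $b\otimes b$ plays the role here that vorticity plays in the Euler equations, Theorem 1 is the counterpart for (1) of Elgindi's theorem [El].

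### Method

The field is a sum of blocks at geometrically decreasing scales. Each block drives a Stokes flow, which is nearly a linear strain at smaller scales. This strain stretches the field in the smaller blocks and strengthens their Lorentz force. Cascades of this kind were built for the Euler equations by Córdoba, Martínez-Zoroa and Zheng [CMZ]; see also [BC]. As in [El], the small parameter comes from letting many scales act together.

Three further ingredients are needed for (1).

- We estimate $b$ and $b\cdot\nabla b$, never $\nabla b$, in the spirit of tangential regularity [Ch]. This permits the rapidly oscillating blocks used in two dimensions.
- A duality argument lets us prescribe the strain produced by a block as a function of its stretching, although the magnetic stress is nonnegative.
- Subtracting the steady Stokes flow makes inertia a small error. This is a variant of Hoff's effective flux [Ho].

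We write $\|\cdot\|_{a,c}$ for the Lorentz norm of $L^{a,c}$, and $(\nabla u)_{ij}=\partial_ju_i$. The Leray projector is $\mathbb P$. We freely use Calderón–Zygmund estimates and maximal regularity for the heat equation.

## 2. Local theory

**Proposition 3.** Admissible data have a unique strong solution on a maximal interval $[0,T)$. It satisfies the energy equality. If $T<\infty$, then $\int_0^T\|\nabla u\|_\infty\,dt=\infty$.

*Proof.* Let $u\in\mathcal X_T$ be any divergence-free field. Its flow $X(t)$ is bi-Lipschitz, preserves volume and belongs to $W^{2,p}_{\rm loc}$. The unique bounded solution of the induction equation is given by $b\circ X=(b_0\cdot\nabla)X$, and it is divergence-free.

Introduce the symmetric operator
$$
\mathcal DZ=\partial_j(b_{0,j}b_{0,k}\partial_kZ)=\nabla^2Z(b_0,b_0)+f_0\cdot\nabla Z .
$$
For a test field $\varphi$, a change of variables gives
$$
\langle f,\varphi\rangle=-\int (b_0\cdot\nabla)(\varphi\circ X)\cdot(b_0\cdot\nabla)X=\int(\varphi\circ X)\cdot\mathcal DX .
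$$
Together with the chain rule, this yields
$$
f\circ X=\mathcal DX,\qquad \mathcal D(\varphi\circ X)=\big(f\cdot\nabla\varphi+\nabla^2\varphi(b,b)\big)\circ X. \tag{3}
$$
Since $\partial_tX=u\circ X$, we obtain
$$
\partial_t(b\circ X)=(\nabla u\,b)\circ X,\qquad
\partial_t(f\circ X)=\big(\nabla u\,f+\nabla^2u(b,b)\big)\circ X. \tag{4}
$$
With $V(t)=\int_0^t\|\nabla u\|_\infty$, it follows that
$$
\|b(t)\|_\infty\le e^{V}\|b_0\|_\infty,\qquad
\|f(t)\|_{\mathcal L}\le e^{2V}\Big(\|f_0\|_{\mathcal L}+\|b_0\|_\infty^2\int_0^t\|\nabla^2u\|_{\mathcal L}\Big). \tag{5}
$$

*A difference estimate.* Let $u^1,u^2$ lie in a bounded subset of $\mathcal X_T$. Gronwall's inequality gives $\|X^1-X^2\|_2\le C\int_0^t\|u^1-u^2\|_2$. By the symmetry of $\mathcal D$,
$$
\langle f^1-f^2,\varphi\rangle=\int\big(\varphi(X^1)-\varphi(X^2)\big)\cdot\mathcal DX^1+\int\mathcal D(\varphi\circ X^2)\cdot(X^1-X^2).
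$$
In the first integral use $|\varphi(x)-\varphi(y)|\le C|x-y|(\mathcal M|\nabla\varphi|(x)+\mathcal M|\nabla\varphi|(y))$, where $\mathcal M$ is the maximal function. In the second use (3). Since $H^1\subset L^{2p/(p-2)}$, both integrals are at most $C\|X^1-X^2\|_2\|\varphi\|_{H^2}$. Hence
$$
\|f^1(t)-f^2(t)\|_{H^{-2}}\le C\int_0^t\|u^1-u^2\|_2 . \tag{6}
$$

*Existence and uniqueness.* Consider the divergence-free $u$ with $u(0)=u_0$ and $\|u-e^{t\Delta}u_0\|_{\mathcal X_T}\le1$, where $T\le1$. This set is closed in $L^2_{t,x}$. Map $u$ to the solution of
$$(\partial_t-\Delta)\tilde u=\mathbb P(f-u\cdot\nabla u),\qquad \tilde u(0)=u_0.$$
By (5), the right side is bounded in $L^\infty_t\mathcal L$, uniformly in $T\le1$. Maximal regularity shows that the set is preserved for small $T$.

The solution of $(\partial_t-\Delta)z=F+\operatorname{div}J$, $z(0)=0$, satisfies
$$\|z\|_{L^2_{t,x}}\le C\|F\|_{L^2_tH^{-2}}+C\sqrt T\|J\|_{L^2_{t,x}}.$$
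With (6), the map is therefore a contraction in $L^2_{t,x}$ for small $T$. The same estimate, on successive short intervals, proves uniqueness. The energy equality follows from (4), which gives $\frac12\frac d{dt}\|b\|_2^2=-\int f\cdot u$.

*Continuation.* Suppose $T$ and $V(T)$ are finite. Then $b$ is bounded in $L^1\cap L^\infty$. For $2\le k<\infty$, Duhamel's formula gives $\|u(t)\|_k\le C+C\int_0^t\|\nabla u\|_\infty\|u\|_k$, so $u$ is bounded in $L^k$. The operator $e^{t\Delta}\mathbb P\operatorname{div}:L^4\to L^\infty$ has integrable norm $Ct^{-1/2-d/8}$, so $u$ is bounded in $L^\infty$ as well.

Maximal regularity, interpolation for $\|\nabla u\|_{\mathcal L}$, and (5) now give
$$\|u\|_{\mathcal X_t}^{\bar p}\le C+C\int_0^t\|u\|_{\mathcal X_\tau}^{\bar p}\,d\tau.$$
Thus $u\in\mathcal X_T$, the data at time $T$ are admissible, and the solution extends. ∎

## 3. A block with prescribed strain

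Write $x=(x',x_d)$, and call a vector *horizontal* if its last component vanishes. Put
$$
E=\operatorname{diag}(1,\dots,1,1-d),\qquad D_w=e^{wE},\qquad \mathcal G=O(d-1)\times O(1).
$$
A vector field $F$ is *symmetric* if $F(Ox)=OF(x)$ for all $O\in\mathcal G$. Such a field is odd. Moreover, $F'$ vanishes on $\{x'=0\}$, and $F_d$ vanishes on $\{x_d=0\}$.

The fundamental solution of the Stokes system is
$$
S=\frac1{4\pi}\Big(-I\log|x|+\frac{x\otimes x}{|x|^2}\Big)\quad(d=2),\qquad
S=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big)\quad(d=3).
$$
Let $F$ be symmetric, with compact support away from the origin. The matrix $\nabla(S*F)(0)$ is trace-free and commutes with $\mathcal G$. Therefore
$$
\nabla(S*F)(0)=\Big(\int K\cdot F\Big)E,\qquad K_j=\frac{\partial_dS_{dj}}{d-1}. \tag{7}
$$
The kernel $K$ is homogeneous of degree $1-d$. Its horizontal part is
$$
K'=\frac{x_1(x_1^2-x_2^2)}{4\pi|x|^4}\quad(d=2),\qquad K'=\frac{(|x|^2-3x_3^2)\,x'}{16\pi|x|^5}\quad(d=3).
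$$

Fix $L,R>0$. For $w\le L$ and $|y_d|\ge1/R$ we have $|D_wy|\ge e^{(1-d)w}/R$ and $\|D_w\|\le e^{dL}e^{(1-d)w}$. So any $\Phi$ that is smooth off the origin and homogeneous of negative degree satisfies
$$
|\Phi(D_wy)|+|\nabla_y[\Phi(D_wy)]|\le C(\Phi,L,R)\qquad(w\le L,\ |y_d|\ge1/R). \tag{8}
$$

A *profile* is a $\mathcal G$-invariant real function $h\in C_c^\infty(\{y'\ne0,\ y_d\ne0\})$. Associate with it the horizontal force
$$
G=\partial_1(h^2)\,e_1\quad(d=2),\qquad G=-h^2\,\frac{(y',0)}{|y'|^2}\quad(d=3),
$$
and the response
$$
\psi_h(w):=\int K(D_wy)\cdot G(y)\,dy=e^w\int g(D_wy)\,h(y)^2\,dy .
$$
The second equality follows by integration by parts if $d=2$, and directly if $d=3$, with
$$
g=\frac{x_1^4-6x_1^2x_2^2+x_2^4}{4\pi|x|^6}\quad(d=2),\qquad g=\frac{3x_3^2-|x|^2}{16\pi|x|^5}\quad(d=3).
$$

**Lemma 4.** For every $L>0$ there is a profile $h$ such that
$$|\psi_h(w)-e^{-|w|}|\le\tfrac18e^{-L}\qquad\text{for all }w\le L .$$

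*Proof.* Let $y^0=e_1+e_d$ and $g_0(\tau)=g(D_\tau y^0)$. The function $g_0$ is continuous, not identically zero, and decays exponentially at both ends of $\mathbb R$. We claim that
$$\int_{\mathbb R}g_0=0.$$
If $d=2$, the substitution $\tan\phi=e^{-2\tau}$ turns this integral into a multiple of $\int_0^{\pi/2}\cos4\phi\,d\phi$. If $d=3$, the substitution $c=(1+e^{6\tau})^{-1/2}$ turns it into a multiple of $\int_0^1(3c^2-1)\,dc$. Both vanish.

Let $\mathcal C$ be the convex cone of finite sums $\sum_ic_ie^wg_0(w+\tau_i)$ with $c_i\ge0$. We show that $\mathcal C$ is dense in $C_0((-\infty,L])$. Otherwise, the Hahn–Banach theorem gives a nonzero finite signed measure $\nu$ on $(-\infty,L]$ such that
$$F(\tau):=\int g_0(w+\tau)\,e^w\,d\nu(w)\ge0\qquad\text{for all }\tau\in\mathbb R.$$
The function $F$ is continuous, and $\int F=0$ by Fubini. Hence $F=0$. The Fourier transform of $g_0$ is real-analytic and not identically zero. So the Fourier transform of the finite measure $e^w\nu$ vanishes on a dense set. This forces $\nu=0$, a contradiction.

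Choose an element of $\mathcal C$, with distinct $\tau_i$, within $e^{-L}/16$ of $e^{-|w|}$. Take $h=\sum_i\sqrt{c_i}\,h_i$, where the $h_i$ are profiles with $\|h_i\|_2=1$, supported in disjoint neighbourhoods of the orbits $\mathcal GD_{\tau_i}y^0$. By (8), $\psi_h$ converges uniformly on $(-\infty,L]$ to the chosen element as these neighbourhoods shrink. ∎

## 4. The cascade

Let $\beta\ge200$ and $\varepsilon=1/n_0$, where $n_0\ge\beta$ is an integer. For $n\ge0$ put
$$
M_n=e^{\varepsilon n},\qquad m_n=\varepsilon M_n,\qquad a_n=\beta\varepsilon\,(n-n_0)_+ .
$$
Summing geometric series gives
$$
\sum_{j<k}m_j\le M_k,\qquad \sum_{j<k}m_j\ge\frac{M_k}2\ \ (k\ge n_0),\qquad
\varepsilon\sum_{i\ge0}e^{-(\beta/2-1)\varepsilon i}\le\frac4{\beta-2}. \tag{9}
$$
In the next lemma, $\mu_n$ is the strain produced by block $n$, $\lambda_n$ is the strain it receives, and $w_n$ measures its stretching.

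**Lemma 5.** Let $\mu_n\in C([0,t_*])$ for $n\ge0$, and define
$$
\lambda_n=\sum_{j<n}\mu_j,\qquad w_n(t)=-a_n+\int_0^t\lambda_n. \tag{10}
$$
Assume that $w_n(t_*)<0$ for some $n$, and that for every $n$
$$
|\mu_n|\le2m_n\min(1,e^{w_n}),\qquad \mu_n\ge m_n/2\ \text{ whenever }w_n\ge0. \tag{11}
$$
Then the following hold.

(a) $t_*\le6\beta$. For all $n$,
$$\lambda_n\ge0,\qquad w_n\le12\beta,\qquad \int_0^{t_*}m_n\min(1,e^{w_n})\,dt\le7\beta\varepsilon.$$

(b) The index $N(t)=\min\{n:w_n(t)<0\}$ is nondecreasing, $N(0)=n_0+1$, and
$$w_n(t)\le-\tfrac12\beta\varepsilon\,(n-N(t))\qquad\text{for }n\ge N(t).$$
It takes the value $k$ for a time at most $6\beta\varepsilon/M_k$. If $n_0<k<N(t_*)$, this time is at least $\beta\varepsilon/(4M_k)$.

*Proof.* For $n\le n_0$ we have $a_n=0$, and induction gives $\lambda_n,w_n\ge0$. Set $t_n=0$ for these $n$. For $n>n_0$, let $t_n$ be the first zero of $w_n$, or $t_*$ if there is none. We prove by induction on $n>n_0$ that
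$$
\lambda_n\ge0,\qquad 0\le t_n-t_{n-1}\le\frac{6\beta\varepsilon}{M_n},\qquad \int_0^{t_n}m_ne^{w_n}\,dt\le25\varepsilon. \tag{12}
$$

Assume (12) for the preceding indices. For $n_0\le j<n$ and $t\le t_j$,
$$
|w_{j+1}(t)-w_j(t)+\beta\varepsilon|=\Big|\int_0^t\mu_j\Big|\le50\varepsilon\le\tfrac12\beta\varepsilon. \tag{13}
$$
In particular $w_n<w_{n-1}\le0$ on $[0,t_{n-1}]$, so $t_n\ge t_{n-1}$.

Let $n_0<k\le n$ and $t_{k-1}<t<t_k$. Then $w_j(t)\ge0$ for $j<k$. By (13), $w_j(t)\le-\frac12\beta\varepsilon(j-k)$ for $k\le j\le n$. Thus (9) and (11) give
$$
\lambda_n(t)\ge\frac{M_k}4-\frac{8M_k}{\beta-2}\ge\frac{M_k}8. \tag{14}
$$
For $t>t_{n-1}$, all $w_j$ with $j<n$ are nonnegative, so $M_n/4\le\lambda_n\le2M_n$. This proves $\lambda_n\ge0$ on $[0,t_*]$.

If $t_{n-1}=t_*$, then $t_n=t_*$. Otherwise $w_{n-1}(t_{n-1})=0$, and (13) gives $-\frac32\beta\varepsilon\le w_n(t_{n-1})\le-\frac12\beta\varepsilon$. Hence $t_n-t_{n-1}\le6\beta\varepsilon/M_n$. If $w_n(t_n)=0$, we also have $t_n-t_{n-1}\ge\beta\varepsilon/(4M_n)$. Finally,
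$$
\int_0^{t_n}m_ne^{w_n}\,dt\le\sum_{n_0<k\le n}\frac{6\beta\varepsilon}{M_k}\,\varepsilon M_n\,e^{-\beta\varepsilon(n-k)/2}\le\frac{24\beta\varepsilon}{\beta-2}\le25\varepsilon .
$$
This proves (12), and with it (b).

By hypothesis and monotonicity, $t_k=t_*$ for large $k$. Summing (12) gives $t_*-t_n\le6\beta/M_n$ for every $n$. Since $w_n\le0$ up to time $t_n$ and $\lambda_n\le2M_n$, we get $w_n\le12\beta$. The integral in (a) is at most $25\varepsilon+6\beta\varepsilon\le7\beta\varepsilon$. ∎

## 5. The initial data

Choose $\beta\ge200$ with $\beta(1-d/q)\ge1$, and put $L=13\beta$. Take $h$ from Lemma 4, and choose $R\ge2$ such that
$$\Sigma:=\operatorname{supp}h\subset\{2/R\le|y'|\le R/2,\ \ 2/R\le|y_d|\le R/2\}.$$
Set
$$R_1=2Re^{dL},\qquad A=8R_1^2,\qquad \ell_n=\delta A^{-n}\quad(0<\delta\le1).$$
We then choose $\varepsilon$ small, and finally $\delta$ small. **Constants $C$ may depend on $Q,\beta,h,R$, but not on $n,\varepsilon,\delta$ or $p$.**

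### Geometry

Given numbers $w_n\le L$, define
$$
H_n=\ell_ne^{(1-d)w_n},\qquad \mathcal A_n=\{H_n/R_1\le|x|\le R_1H_n\}.
$$
Two facts follow directly from the definitions.

**(G1)** If $\operatorname{dist}(y,\Sigma)\le1/R$ and $x=\ell_nD_{w_n}y$, then the segment from $(0,x_d)$ to $x$ lies in $\mathcal A_n$.

**(G2)** If $|w_{n+1}-w_n|\le1/4$, then $H_{n+1}/H_n\le1/(4R_1^2)$. The outer radius of $\mathcal A_{n+1}$ is then at most a quarter of the inner radius of $\mathcal A_n$.

### The blocks

If $d=3$, let $B_n=\bar B_n=he_\theta$. Then $B_n\cdot\nabla B_n=G$.

If $d=2$, let $\kappa_n=e^{2a_n}/\varepsilon$ and
$$
B_n=(\partial_2,-\partial_1)\big(\sqrt2\,\kappa_n^{-1}h\sin\kappa_ny_2\big),\qquad \bar B_n=\sqrt2\,h\cos(\kappa_ny_2)\,e_1 .
$$
Then $B_n=\bar B_n+O(\kappa_n^{-1})$. The leading oscillations cancel in the force:
$$
B_n\cdot\nabla B_n=2h\,\partial_1h\,(\cos^2\kappa_ny_2+\sin^2\kappa_ny_2)\,e_1+O(\kappa_n^{-1})=G+O(\kappa_n^{-1}).
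$$

In both dimensions, $B_n$ is divergence-free, $\bar B_n$ is horizontal, and $C^{-1}\le\|\bar B_n\|_\infty\le C$ for small $\varepsilon$. Moreover,
$$
|e^{a_n}D_{-a_n}B_n-\bar B_n|+|e^{a_n}D_{-a_n}(B_n\cdot\nabla B_n)-G|\le C\varepsilon. \tag{15}
$$

Define $b_0=\sum_{n\ge0}b_{0,n}$ by
$$
b_{0,n}(\ell_nD_{-a_n}y)=\sqrt{m_n}\,D_{-a_n}B_n(y).
$$
Each $b_{0,n}$ is divergence-free, and its force is
$$f_{0,n}(\ell_nD_{-a_n}y)=m_n\ell_n^{-1}D_{-a_n}(B_n\cdot\nabla B_n)(y).$$
By (G1) and (G2) with $w_n=-a_n$, the supports are disjoint and accumulate only at the origin.

### Regularity

The support of $b_{0,n}$ has measure at most $C\ell_n^d$. Direct differentiation gives
$$\|\nabla^kb_{0,n}\|_\infty\le C_\varepsilon\sqrt{m_n}\,e^{-a_n}(e^{a_n}/\ell_n)^k,\qquad k=0,1,2.$$
By interpolation and (15), for $0<s<1$,
$$
\begin{aligned}
\|b_{0,n}\|_{H^{s_0}}&\le C_\varepsilon\sqrt{m_n}\,e^{(s_0-1)a_n}\ell_n^{d/2-s_0},\\
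\|b_{0,n}\|_{W^{s,q}}&\le C_{\varepsilon,s}\sqrt{m_n}\,e^{(s-1)a_n}\ell_n^{d/q-s},\\
\|f_{0,n}\|_p&\le C\,m_ne^{-a_n}\ell_n^{d/p-1}.
\end{aligned}
$$
For $n\ge n_0$ these bounds are geometric sequences, with respective ratios
$$
e^{\varepsilon/2+(s_0-1)\beta\varepsilon}A^{s_0-d/2},\qquad e^{\varepsilon/2-(1-s)\beta\varepsilon}A^{s-d/q},\qquad e^{-(\beta-1)\varepsilon}A^{1-d/p}.
$$
The first ratio is less than $1$ for small $\varepsilon$. Once $\varepsilon$ is fixed, the other two are less than $1$ if $s>d/q$ and $p>d$ are close enough to $d/q$ and $d$. Hence $b_0\in H^{s_0}\cap W^{s,q}$ and $f_0=\sum f_{0,n}\in L^p$, and the data $(0,b_0)$ are admissible.

Let $b_*$ be this field for $\delta=1$, so that $b_0=b_*(\cdot/\delta)$. The scaling $(u,b)\mapsto\delta\,(u,b)(\delta^2t,\delta x)$ preserves (1) and sends the data $(0,b_0)$ to $(0,\delta b_*)$. It therefore suffices to prove Theorem 1 for the data $(0,b_0)$, with $T\asymp1$ uniformly in small $\delta$.

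## 6. Proof of Theorem 1

Let $(u,b)$ be the strong solution with data $(0,b_0)$, on its maximal interval $[0,T)$.

For each $O\in\mathcal G$ we have $b_0(Ox)=\pm Ob_0(x)$, with a sign depending only on $O$. The system is invariant under $\mathcal G$ and under $b\mapsto-b$. By uniqueness, $b$ keeps this symmetry, and $u$ and $f$ are symmetric. For $d=3$ this is the form (2).

### Rescaled variables

For $y\in\Sigma$ let $\Xi_n(t,y)=X(t,\ell_nD_{-a_n}y)$. This map multiplies volume by $\ell_n^d$. Its image avoids the origin, because $X(t,0)=0$. Put
$$
f_n=f\,\mathbf 1_{\Xi_n(t,\Sigma)},\qquad U_n=S*f_n,\qquad \mu_n=\int K\cdot f_n .
$$
By (3), $f=\sum f_n$. By (7), $\nabla U_n(0)=\mu_nE$.

Define $\lambda_n$ and $w_n$ by (10), and let $\gamma_n=m_ne^{w_n}$. Define $Y_n,\mathsf B_n,\mathsf F_n$ on $\Sigma$ by
$$
\Xi_n=\ell_nD_{w_n}Y_n,\qquad b\circ\Xi_n=\sqrt{m_n}\,e^{w_n}\mathsf B_n,\qquad f\circ\Xi_n=\gamma_n\ell_n^{-1}\mathsf F_n .
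$$
Changing variables,
$$
\|f_n\|_{d,1}=\gamma_n\|\mathsf F_n\|_{d,1},\qquad \mu_n=\gamma_n\int_\Sigma K(D_{w_n}Y_n)\cdot\mathsf F_n\,dy. \tag{16}
$$
With $\zeta_n(x)=u(x)-\lambda_nEx$, the flow equation and (4) become
$$
\begin{aligned}
\partial_tY_n&=\ell_n^{-1}D_{-w_n}\zeta_n(\Xi_n),\\
\partial_t\mathsf B_n&=\lambda_n(E-I)\mathsf B_n+\nabla\zeta_n(\Xi_n)\mathsf B_n,\\
\partial_t\mathsf F_n&=\lambda_n(E-I)\mathsf F_n+\nabla\zeta_n(\Xi_n)\mathsf F_n+e^{w_n}\ell_n\nabla^2\zeta_n(\Xi_n)(\mathsf B_n,\mathsf B_n).
\end{aligned} \tag{17}
$$
Measure the error by
$$
\eta_n(t)=\|Y_n-y\|_{L^\infty(\Sigma)}+\|\mathsf B_n-\bar B_n\|_{L^\infty(\Sigma)}+\|\mathsf F_n-G\|_{L^{d,1}(\Sigma)} .
$$
By (15), $\eta_n(0)\le C\varepsilon$.

### The bootstrap

We first justify a continuity argument with infinitely many blocks. On a compact subinterval of $[0,T)$, the quantities $|\lambda_n|\le\int|K||f|\le C\|f\|_{d,1}$ are bounded uniformly in $n$. In particular, $w_n\to-\infty$ as $n\to\infty$. Symmetry gives $|u'|\le\|\nabla u\|_\infty|x'|$ and $|u_d|\le\|\nabla u\|_\infty|x_d|$. Also,
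$$
\|\ell_n\nabla^2\zeta_n(\Xi_n)\|_{L^{d,1}(\Sigma)}=\|\nabla^2\zeta_n\|_{L^{d,1}(\Xi_n(t,\Sigma))}, \tag{18}
$$
which is at most $C_p\|\nabla^2u\|_p$. Gronwall's inequality in (17) shows that the families $(w_n)$ and $(\eta_n)$ are equicontinuous on the subinterval.

Now assume, for some $t_*\in(0,T)$, that
$$
\eta_n\le\sqrt\varepsilon,\qquad w_n\le L=13\beta\qquad\text{on }[0,t_*],\text{ for all }n. \tag{19}
$$
We will show that $t_*\le6\beta$, $w_n\le12\beta$ and $\eta_n\le C\varepsilon$. For small $\varepsilon$, equicontinuity then extends these bounds to all of $[0,T)$.

### Step 1. The strains

By (16), (8) and (19), $|\mu_n/\gamma_n-\psi_h(w_n)|\le C\sqrt\varepsilon\le e^{-L}/8$. Lemma 4 gives
$$
\Big|\frac{\mu_n}{m_n}-\min(1,e^{2w_n})\Big|\le\tfrac14e^{w_n-L}\le\tfrac14\min(1,e^{w_n}).
$$
Thus (11) holds, and Lemma 5 applies. We obtain $t_*\le6\beta$, $w_n\le12\beta$, $\lambda_n\ge0$, and
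$$
\int_0^{t_*}\gamma_n\,dt\le7\beta e^L\varepsilon,\qquad |w_{n+1}-w_n|\le15\beta\varepsilon\le\tfrac14. \tag{20}
$$
By (G1) and (G2), block $n$ lies in $\mathcal A_n(t)$, and these annuli are separated. Also $H_n\le H_0=\delta$.

### Step 2. Inertia

Let $\sigma=b\otimes b$. On block $n$, whose volume is at most $C\ell_n^d$, we have $|\sigma|\le Cm_n$. Take $\varepsilon$ so small that $e^{Q\varepsilon}\le2$. Then
$$
\|\sigma(t)\|_k\le C\Big(\sum_nm_n^k\ell_n^d\Big)^{1/k}\le C\delta^{d/k}\qquad(1\le k\le Q). \tag{21}
$$
For $k\le4$ this is at most $C\sqrt\delta$.

Let $U=S*f=\sum U_n$. Then $U=\mathcal T\sigma$, where $\mathcal T=(-\Delta)^{-1}\mathbb P\operatorname{div}$ has a kernel homogeneous of degree $1-d$. The operator $\nabla\mathcal T$ is bounded on $L^4$, and $\mathcal T:L^k\to L^4$ is bounded for $1/k=1/4+1/d$. Hence $\|U\|_{W^{1,4}}\le C\sqrt\delta$.

By (4),
$$\partial_t\sigma=-\partial_j(u_j\sigma)+\nabla u\,\sigma+\sigma\,\nabla u^{\mathsf T}.$$
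Put $Z(t)=\|u(t)\|_{W^{1,4}}$, so that $\|u\|_\infty\le CZ$. The same operator bounds give
$$
\|\partial_tU\|_4\le C\|u\|_\infty\|\sigma\|_4+C\|\nabla u\|_4\|\sigma\|_d\le C\sqrt\delta\,Z .
$$
The remainder $v=u-U$ solves
$$
(\partial_t-\Delta)v=-\mathbb P(u\cdot\nabla u)-\partial_tU,\qquad v|_{t=0}=-U|_{t=0}.
$$
The right side has $L^4$ norm at most $CZ(Z+\sqrt\delta)$. Since $t_*\le6\beta$,
$$
Z(t)\le C\sqrt\delta+C\int_0^t(t-\tau)^{-1/2}Z(Z+\sqrt\delta)\,d\tau .
$$
The function $Z$ is continuous and $Z(0)=0$. For small $\delta$ it follows that $Z\le C\sqrt\delta$.

Apply maximal regularity to the Duhamel term of $v$, and the bound $\|\nabla^2e^{t\Delta}\varphi\|_4\le Ct^{-1/2}\|\nabla\varphi\|_4$ to its initial value. This gives the first estimate below. The second follows from the $L^4\to L^\infty$ heat bounds:
$$
\int_0^{t_*}\|v\|_{W^{2,4}}\,dt\le C\sqrt\delta\le\varepsilon,\qquad \|\nabla v(t)\|_\infty\le Ct^{-d/8}. \tag{22}
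$$
Here $\delta$ is taken small in terms of $\varepsilon$.

### Step 3. The velocity is nearly linear on each annulus

Define
$$
\mathcal N_n[\zeta]=H_n^{-1}\|\zeta\|_{L^\infty(\mathcal A_n)}+\|\nabla\zeta\|_{L^\infty(\mathcal A_n)}+\|\nabla^2\zeta\|_{L^{d,1}(\mathcal A_n)},
$$
and decompose
$$
\zeta_n=\sum_{j<n}(U_j-\mu_jEx)+U_n+\sum_{j>n}U_j+v .
$$
All these fields vanish at the origin. By (16) and (19), $\|f_j\|_{d,1}\le C\gamma_j$. Since $f_j$ is supported in $\mathcal A_j$, also $\|f_j\|_1\le C\gamma_jH_j^{d-1}$.

*Outer blocks, $j<n$.* On the ball $|x|\le R_1H_n$, separation gives $|\nabla^2U_j|\le C\|f_j\|_1H_j^{-d}\le C\gamma_j/H_j$. By Taylor's formula,
$$\mathcal N_n[U_j-\mu_jEx]\le C\gamma_jH_n/H_j.$$

*The block itself.* We have $\nabla S\in L^{d/(d-1),\infty}$, and singular integrals are bounded on $L^{d,1}$. Hence $\|\nabla U_n\|_\infty+\|\nabla^2U_n\|_{d,1}\le C\gamma_n$, and $\mathcal N_n[U_n]\le C\gamma_n$.

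*Inner blocks, $j>n$.* Since $f_j$ is odd, $\int f_j=0$. On $\mathcal A_n$ this gives $|\nabla^iU_j|\le C\|f_j\|_1H_jH_n^{1-d-i}$ for $i=0,1,2$. Thus
$$\mathcal N_n[U_j]\le C\gamma_j(H_j/H_n)^d.$$

*The remainder.* Since $4>d$ and $H_n\le1$, we have $\mathcal N_n[v]\le C\|v\|_{W^{2,4}}$.

Adding these bounds, and using (G2), (20) and (22),
$$
\int_0^{t_*}\mathcal N_n[\zeta_n]\,dt\le C\sum_j2^{-|j-n|}\int_0^{t_*}\gamma_j\,dt+C\varepsilon\le C\varepsilon. \tag{23}
$$

### Step 4. Closing the bootstrap

The horizontal part $\zeta_n'$ vanishes on $\{x'=0\}$. Integrating along the segment in (G1) gives $|\zeta_n'(\Xi_n)|\le\mathcal N_n[\zeta_n]\,|\Xi_n'|$. The last component of $\zeta_n(\Xi_n)$ is at most $H_n\mathcal N_n[\zeta_n]$ in absolute value. The first equation of (17) therefore gives $|\partial_tY_n|\le C\mathcal N_n[\zeta_n]$.

The matrix $\lambda_n(E-I)=\operatorname{diag}(0,\dots,0,-d\lambda_n)$ annihilates the horizontal fields $\bar B_n$ and $G$. Its evolution operator is a contraction, because $\lambda_n\ge0$. Apply Duhamel's formula to $\mathsf B_n-\bar B_n$ and $\mathsf F_n-G$. By (18), (19) and (23),
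$$
\eta_n(t)\le\eta_n(0)+C\int_0^t\mathcal N_n[\zeta_n]\,d\tau\le C\varepsilon .
$$
This closes the bootstrap. All the estimates above hold on $[0,T)$, and $T\le6\beta$.

### Step 5. The singularity

From now on, constants may depend on $\varepsilon$. Write $N=N(t)$. We have $0\le w_n\le L$ for $n<N$, and the decay of Lemma 5(b) for $n\ge N$. Since $\|\mathsf B_n\|_\infty\asymp1$,
$$
\|b(t)\|_\infty^2\asymp\sup_nm_ne^{2w_n}\asymp M_N,\qquad \|\nabla U(t)\|_\infty\le C\sum_n\gamma_n\le CM_N .
$$
Conversely, $\nabla U(t,0)=(\sum_n\mu_n)E$, and $\sum_n\mu_n\ge M_N/8$ as in (14). So $\|\nabla U\|_\infty\asymp M_N$.

If $N$ stayed bounded, (22) would give $\int_0^T\|\nabla u\|_\infty<\infty$, contradicting Proposition 3. Hence $N(t)\to\infty$. Summing the upper and lower time bounds of Lemma 5(b) gives
$$T-t\asymp M_{N(t)}^{-1}.$$
In particular $T\asymp1$. Since $\nabla v$ is bounded near $T$, assertion 2 follows.

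For assertion 3, the bound on $Z$ controls $\|u\|_\infty$, and (21) controls $\|b\|_Q$ and $\|\nabla U\|_Q$. Near $T$, the field $\nabla v$ is bounded in $L^4\cap L^\infty$.

Finally, $b_0\in W^{s,q}$ is Hölder continuous. For small $\alpha>0$, the flow $X$ is $C^{1,\alpha}$ on compact subintervals of $[0,T)$. Hence $b=(\nabla X\,b_0)\circ X^{-1}$ is bounded in $C^\alpha$ there. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

Suppose that the maximal time $T$ is finite. In this section constants may depend on $T$, $p$ and the data.

The form (2) persists by uniqueness. Let $\rho=(b_\theta/r)^2$. Since $X$ commutes with rotations about the axis, $\rho\circ X=\rho_0$. Thus $\|\rho(t)\|_{3/2,\infty}$ is constant. Also $f=-\rho\,re_r$, so
$$
\|f(t)\|_{\mathcal L}\le e^{W(t)}\|f_0\|_{\mathcal L},\qquad W(t):=\int_0^t\|u_r/r\|_\infty\,d\tau. \tag{24}
$$
Write $\omega=\operatorname{curl}u=\Omega\,re_\theta$, so that $|\Omega|\le|\nabla\omega|$. We use the known estimate [AHK] for divergence-free axisymmetric fields without swirl:
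$$
\|u_r/r\|_\infty\le C\|\Omega\|_{3,1}. \tag{25}
$$
Split $u=u^1+u^2$, where $u^1=\int_0^te^{(t-\tau)\Delta}\mathbb Pf\,d\tau$. Split $\Omega=\Omega_1+\Omega_2$ accordingly.

### The linear part

We have $\operatorname{curl}f=-\partial_z\rho\,re_\theta$. Let $\Gamma_\tau$ be the heat kernel. Evaluating at $x=(r,0,z)$, and pairing $y_1$ with $-y_1$, gives
$$
\Omega_1(t,x)=-\int_0^t\!\!\int_{y_1>0}\partial_z\Gamma_\tau(x-y)\,\frac{y_1}r\big(1-e^{-ry_1/\tau}\big)\,\rho(t-\tau,y)\,dy\,d\tau .
$$
The middle factor is at most $\min(y_1/r,\,y_1^2/\tau)\le2+4|x-y|^2/\tau$. Hence
$$
|\Omega_1(t)|\le C\int_0^t\tau^{-1/2}e^{2\tau\Delta}\rho(t-\tau)\,d\tau .
$$
The integrand has $L^2$ norm at most $C\tau^{-3/4}$, and $L^\infty$ norm at most $C\tau^{-3/2}$.

Following Meyer [Me], split the integral at an arbitrary $\tau_0>0$. The part with $\tau<\tau_0$ has $L^2$ norm at most $C\tau_0^{1/4}$. The other part is bounded by $C\tau_0^{-1/2}$. Chebyshev's inequality gives $|\{|\Omega_1|>2C\tau_0^{-1/2}\}|\le\tau_0^{3/2}$. This proves the first estimate below. The second follows from maximal regularity and (24):
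$$
\sup_{t<T}\big(\|\Omega_1\|_2+\|\Omega_1\|_{3,\infty}\big)\le C,\qquad \int_0^t\|\Omega_1\|_p\,d\tau\le Ce^{W(t)}. \tag{26}
$$

### The nonlinear part

The function $\Omega_2$ solves
$$
\partial_t\Omega_2-\Big(\Delta+\frac2r\partial_r\Big)\Omega_2=-\operatorname{div}(u\Omega),\qquad \Omega_2(0)=\Omega(0)\in L^2 .
$$
The term $\frac2r\partial_r$ contributes a nonpositive boundary term on the axis to the $L^2$ estimate. On compact subintervals of $[0,T)$ we have $u\Omega\in L^2_{t,x}$. Approximating this source and the initial value by smooth axisymmetric ones shows that $\Omega_2\in L^2_tH^1$ there, and justifies the energy inequality.

Since $\int\Omega_2\,u\cdot\nabla\Omega_2=0$, we obtain
$$
\|\Omega_2(t)\|_2^2+\int_0^t\|\nabla\Omega_2\|_2^2\le\|\Omega(0)\|_2^2+\int_0^t\|u\Omega_1\|_2^2 .
$$
By (26) and the Sobolev inequality in Lorentz spaces,
$$\|u\Omega_1\|_2\le C\|u\|_{6,2}\|\Omega_1\|_{3,\infty}\le C\|\nabla u\|_2.$$
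The energy equality for (1) therefore gives
$$
\Omega_2\in L^2(0,T;H^1)\subset L^1(0,T;L^{3,1}). \tag{27}
$$

### A bound for $W$

Let $\Omega_1^*$ be the decreasing rearrangement of $\Omega_1$. Split the integral $\int_0^\infty\xi^{-2/3}\Omega_1^*(\xi)\,d\xi$ at $\xi=(e+\|\Omega_1\|_p)^{-3p/(p-3)}$ and at $\xi=1$. On the three pieces use the $L^p$, $L^{3,\infty}$ and $L^2$ norms, respectively. By (26),
$$\|\Omega_1\|_{3,1}\le C\log(e+\|\Omega_1\|_p).$$
For $a,W\ge0$ we have $\log(e+a)\le2+W+ae^{-W}$. Use this with $W=W(t)$, and integrate (25) over $[t_0,t]$. By (26) and (27),
$$
W(t)\le W(t_0)+C+C(T-t_0)\,W(t)\qquad(t_0<t<T),
$$
with $C$ independent of $t_0$ and $t$. Choosing $t_0$ close to $T$ shows that $W$ is bounded.

### Conclusion

By (24), $f$ is bounded in $\mathcal L$. The enstrophy inequality
$$\frac d{dt}\|\omega\|_2^2\le2\|u_r/r\|_\infty\|\omega\|_2^2+C\|f\|_2^2$$
shows that $u$ is bounded in $L^6$. Duhamel's formula and $p>3$ now give
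$$
\|\nabla u(t)\|_\infty\le C+C\int_0^t(t-\tau)^{-3/4}\|\nabla u(\tau)\|_\infty\,d\tau .
$$
By the singular Gronwall inequality, $\nabla u$ is bounded on $[0,T)$. This contradicts Proposition 3. ∎
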